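\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\A}{\mathbb A}
\newcommand{\VV}{\mathbb V}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sS}{\mathscr S}
\newcommand{\fL}{\mathfrak L}
\newcommand{\mm}{\mathbf m}
\newcommand{\nn}{\mathbf n}
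\newcommand{\ww}{\mathbf w}
\newcommand{\pr}[1]{\langle #1\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Den}{Den}

\title{Modularity of higher theta series at places of bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that higher theta series for Hermitian shtukas are modular on integral models of arbitrary level, in every corank and every characteristic. The double cover may be ramified, and the legs may meet both the level and the ramification. The series come from an invariant functional on a Weil representation, which we construct on Chow groups. For \'etale covers and corank $m\le n/2$, its top-dimensional part consists of ordinary Schwartz functions, and the nonsingular Fourier coefficients are Zariski closures of special cycles. This range is optimal.
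\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main theorem}
Let $X$ be a smooth, projective, geometrically connected curve over $k=\mathbf F_q$, with function field $F$ and ad\`ele ring $\A$. Let $X'\to X$ be a separable double cover, and let $G=U(m,m)$. For odd $q$ and an \'etale cover, Feng, Yun and Zhang \cite{FYZ2} assembled the special cycles of corank $m$ on the stack $\Sht^r_{U(n)}$ of Hermitian shtukas into a \emph{higher theta series}. They recently proved that it is an automorphic form on $G$ \cite[Theorem 1.1.1]{FYZ4}.

That theorem concerns everywhere unramified data. A classical theta series depends on a Schwartz function, and its modularity is the $G(F)$-invariance of a functional on the whole Weil representation. We prove a statement of this strength for higher theta series, without removing any fiber of the leg map.

The difficulty is that a Schwartz function stops making sense when a leg meets its level. For a shtuka $\cF_\bullet$ over a stack $T$ and an effective divisor $D$ on $X$, let $Z_D\to T$ classify the Frobenius-invariant sections of $\cF_\bullet(D)^m/\cF_\bullet(-D)^m$. Where the legs avoid $D$ this map is finite \'etale, and functions on $Z_D$ are Schwartz functions. Elsewhere it need be neither proper nor flat. We replace functions by cycles, and put
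\[
\sS(T)=\varinjlim_D\CH(Z_D).
\]
Pulling back to the derived special cycles $\cZ(a)$ and pushing forward along $\pi\colon\cZ(a)\to T$ gives a map
\[
\Theta=\sum_a\pi_*\Theta_a\colon\sS(T)\longrightarrow\CH(T).
\]
Here $a$ runs over Hermitian $m\times m$ matrices of rational differentials.

The general definitions are in \S\ref{ss:windows} and \S\ref{ss:theta}. They allow ramified covers, lattices that are not self-dual, and legs of any signature. Our only requirement on $T$ is that it have a \emph{good point} (\S\ref{ss:good}), such as a point of one of the usual moduli stacks whose legs are transcendental over $k$. At a good point the shtuka has an ad\`elic Tate module $\VV$, and $\sS$ is the Schwartz space $\cS(\VV^m)$.

\begin{thm}\label{thm:main}
Let $q$, $X'\to X$, and $m,n,r\ge1$ be arbitrary. Let $T$ be a connected Deligne--Mumford stack, locally of finite type over $k$, carrying a Hermitian shtuka of rank $n$ (Definition \ref{def:shtuka}) with a good point.
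\begin{enumerate}
\item The space $\sS(T)$ carries a smooth representation $\omega$ of $G(\A)$, whose construction gives the Weil representation at the good point.
\item The functional $\Theta$ is $G(F)$-invariant. Thus, for every $\Phi\in\sS(T)$,
\[
\vartheta(g,\Phi)=\sum_a\pi_*\Theta_a(\omega(g)\Phi)
\]
is a smooth function $G(F)\backslash G(\A)\to\CH(T)$, and this is its Fourier expansion along the Siegel parabolic.
\end{enumerate}
\end{thm}

\begin{cor}[Modularity at every level]\label{cor:level}
Suppose that $T$ is integral and that its geometric generic point is good. Let $\Pi$ be the monodromy group acting on $\VV$. Then restriction to the generic point is a $G(\A)$-equivariant surjection
\begin{equation}\label{eq:res}
\sS(T)\longrightarrow\cS(\VV^m)^\Pi .
\end{equation}
\end{cor}

If $T$ has a level $K$ structure at its generic point, then $\Pi$ acts through $K$. So the theta series of every $K$-invariant Schwartz function extends to a modular series on all of $T$, and the $a$th coefficient of the extension is supported on $\cZ(a)$. No regularity of $T$ is needed. The theorem of Feng--Yun--Zhang is the case of one spherical vector.

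\begin{cor}\label{cor:FYZ}
The Modularity Conjecture \cite[Conjecture 4.15]{FYZ2} holds for every similitude line bundle and in every characteristic, including $2$.
\end{cor}

In characteristic $2$ the special cycle classes are understood as derived fundamental classes.

\subsection{Canonical extensions in low corank}
The extension of a generic series depends on a choice of preimage under \eqref{eq:res}. We determine when there is no choice to make. Assume that $X'\to X$ is \'etale, and let $S=\Sht^r_{U(n),\fL}$ be the stack of \cite{FYZ2} with similitude line bundle $\fL$. It has dimension $rn$. For $T$ over $S$, the representation $\sS(T)=\bigoplus_j\sS_j(T)$ is graded by the dimension of cycles.

\begin{thm}\label{thm:low}
\begin{enumerate}
\item Let $T$ be integral of dimension $rn$ and quasi-finite over $S$. If $m\le n/2$, then
\begin{equation}\label{eq:top}
\sS_{rn}(T)\longrightarrow\cS(\VV^m)^\Pi
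\end{equation}
is an isomorphism. Hence $\Theta$ defines a $G(F)$-invariant map $\cS(\VV^m)^\Pi\to\CH_{r(n-m)}(T)$.

If moreover $T\to S$ is \'etale where the legs avoid a finite set of places, then for $\det a\neq0$ the coefficient $\Theta_a(\phi)$ is the Zariski closure of the $\phi$-weighted special cycle on the generic fiber.
\item Let $q$ be odd, $X'$ geometrically connected, $\fL=\cO_X$, and $r\ge2$ even. If $n/2<m\le n$, then \eqref{eq:top} fails to be injective for some component $T$ of $S$. It fails already on the subrepresentation generated by the spherical vector.
\end{enumerate}
\end{thm}

Part (1) applies to the components of the normalization of $S$ in any level cover. Part (2) shows that for $m>n/2$ Schwartz functions do not suffice, even without level structure on the shtukas.

\subsection{Prior work}
The unramified series was shown to be modular on the generic locus in cohomology in \cite{FYZ3}, on the generic locus in Chow groups by Feng--Khan \cite{FK}, and on the whole stack in \cite{FYZ4}. The derived special cycles are from \cite{FYZ2}, and the strategy of geometrizing Poisson summation goes back to \cite{FYZ3}.

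Over number fields, modularity on integral models is known for divisors on unitary Shimura varieties including ramified primes \cite{BHKRY}, for divisors on compact ones with arbitrary level at split places \cite{Qiu}, and in all codimensions on regular orthogonal models \cite{HM}. The closure statement in Theorem \ref{thm:low} is parallel to the flatness theorem of Howard--Madapusi \cite{HM} and to the dimension bound of \cite[\S3]{FYZ4}. Both of those require the corank to be at most about $n/3$. Our count refines the analysis of modification types in \cite[\S3]{FYZ4}. As in \cite{FYZ4}, we use coefficients of characteristic zero and do not treat compactifications.

\subsection{On the proof}
The main point is to define a Fourier transform on $\CH(Z_D)$ although $Z_D\to T$ is not proper. The Chow groups of $Z_D$ and of its dual turn out to be two descriptions of one twisted Chow group of a vector bundle. This uses dimensional reduction, familiar from \cite{Laumon} and \cite[Appendix A]{Davison}. The Gauss identity and the Poisson formula then follow from changes of variable (\S\ref{sec:FT}). They yield a representation and an invariant functional by Weil's method \cite{Weil} (\S\S\ref{sec:Weil}--\ref{sec:mod}). The argument needs neither the Trace Conjecture nor the embedding trick of \cite{FYZ4}.

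A Fourier transform governing relations between divisors on shtukas appears earlier in Ding's work on toy shtukas \cite{Ding}.

\section{Notation}

\subsection{Groups}
Let $F'$ be a quadratic \'etale $F$-algebra with involution $\sigma$, ad\`ele ring $\A'$ and quadratic character $\eta$, and let $X'$ be the normalization of $X$ in $F'$. Fix a nontrivial character $\psi\colon k\to\Qb^\times$ and a smooth character $\chi\colon\A'^\times/F'^\times\to\Qb^\times$ restricting to $\eta^n$. We write $c^*$ for conjugate transpose, and $\Herm_m$ for the $F$-space of Hermitian matrices. Put
\[
\ww=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
\mm(c)=\begin{pmatrix}c&0\\0&c^{*-1}\end{pmatrix},\qquad
\nn(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}.
\]
Then $G$ is the unitary group of $\ww$, and $P=MN$ is its Siegel parabolic. Put $N^-=\ww N\ww^{-1}$.

\subsection{Chow groups}
All stacks are (derived) Deligne--Mumford stacks, locally of finite type over a field containing $k$. We write $\CH(Y)$ for the sum of the Chow groups with $\Qb$-coefficients, viewed as motivic Borel--Moore homology \cite{Khan}. If $Y$ is not quasi-compact, we take in each degree the limit over quasi-compact opens. A quasi-smooth map $j$ has a Gysin pullback $j^!$. These pullbacks are functorial and commute with proper pushforward in derived Cartesian squares \cite[\S3]{Khan}.

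For a section $s$ of a vector bundle, $s^!$ denotes pullback to its derived zero locus. Products are taken over the base $T$. For $B$ smooth over $T$ and $\alpha\in\CH(Y)$, we write $\alpha\times B$ for the pullback to $Y\times B$.

For operations defined over $T$, the sign $\doteq$ means equality up to a locally constant function $T\to\Qb^\times$. This function is required to be independent of the input, and the same function must work after every base change $T'\to T$.

\section{A Fourier transform on Chow groups}\label{sec:FT}

\subsection{Twisted Chow groups}
Put $\wp(u)=u-u^q$. For a function $f$ on a stack $B$, let $C(B,f)$ be the quotient of the Chow group of the cover $\{\wp(z)=f\}$ on which translation by $c\in k$ acts as $\psi(c)$. Equivalently,
\[
C(B,f)=\bigoplus_j\Hom(\cL_f(j)[2j],\omega_B),
\]
where $\cL_f$ is the corresponding Artin--Schreier motive and $\omega_B$ is the dualizing motive. These groups have proper pushforwards and Gysin pullbacks.

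If $Y\subset B$ is closed and $f|_Y=\wp(u)$, then $u$ lifts $Y$ to the cover. So $\alpha\in\CH(Y)$ defines a class $[\alpha;u]\in C(B,f)$. For locally constant $c\colon Y\to k$ we have
\[
[\alpha;u+c]=[\psi(c)\alpha;u].
\]
There is an isomorphism $C(B,f)\cong C(B,f+\wp(u'))$ taking $[\alpha;u]$ to $[\alpha;u+u']$.

Besides the six operations, we use three facts about motives \cite[\S2.1, \S3.2]{Zhou}. A constructible motive vanishes if its geometric stalks do. The Artin--Schreier motive on $\mathbf A^1$ has zero compactly supported cohomology. The endomorphisms of the unit are the locally constant functions.

\begin{lemma}[Dimensional reduction]\label{lem:red}
Let $p\colon B\to Y$ be a torsor under a vector bundle, let $Y_0\subset Y$ be closed, and put $B_0=p^{-1}(Y_0)$. Suppose that on each geometric fiber outside $Y_0$, the function $f$ is congruent modulo the image of $\wp$ to a nonconstant affine-linear function. Then $p_!\cL_f\to p_!(\cL_f|_{B_0})$ is an isomorphism. Hence so is the pushforward $C(B_0,f)\to C(B,f)$.
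\end{lemma}

\begin{proof}
By base change, the stalks of $p_!\cL_f$ vanish outside $Y_0$. The second assertion follows by adjunction.
\end{proof}

\begin{lemma}\label{lem:two}
Let $L_1,L_2\subset B$ both arise as $B_0$ in Lemma \ref{lem:red}, for fibrations defined over $T$. Suppose that both are vector bundles of rank $d$ over $T$ and that $f|_{L_i}=\wp(u_i)$. Then for any $(Y,f')$ over $T$ the maps
\[
C(Y,f')\to C(Y\times B,f'+f),\qquad\alpha\mapsto\alpha\times[L_i;u_i],
\]
are isomorphisms, and $\alpha\times[L_1;u_1]\doteq\alpha\times[L_2;u_2]$.
\end{lemma}

\begin{proof}
Each $(L_i,u_i)$ identifies the $!$-pushforward of $\cL_f$ to $T$ with $\Qb(-d)[-2d]$. The displayed maps are induced by these identifications. The two identifications differ by an automorphism of the unit.
\end{proof}

\begin{cor}\label{cor:sign}
Let $V$ be a vector bundle on $T$ and let $s\colon Y\to V^*$ be a $T$-morphism. For $\alpha\in\CH(Y)$,
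\[
[\alpha\times0;0]\doteq[s^!\alpha\times V;0]\quad\text{in }C(Y\times V,\pr{s,-}).
\]
The same holds for $s\colon Y\to V'^*$ and the function $\pr{s,\tau(-)}$, if $\tau\colon V\to V'$ is the relative Frobenius on one summand and the identity on a complement.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem:two} to the two axes in $(V^*\times V,\pr{-,-})$, and pull back along the graph of $s$. For the second assertion, pull back further along the finite flat map $\tau$. This multiplies the class of the zero section by $\deg\tau$.
\end{proof}

\subsection{Frobenius relations}
Let $V_0,\dots,V_{r-1}$ be vector bundles on $T$, and put $V_r=\Frob^*V_0$. Write
\[
V=\bigoplus_{i<r}V_i,\qquad V'=\bigoplus_{i>0}V_i,\qquad E=V\oplus V'.
\]
Let $\Delta\subset E$ be the graph of the additive map
\[
\tau\colon V\to V',\qquad(v_0,\dots,v_{r-1})\mapsto(v_1,\dots,v_{r-1},v_0^{(q)}).
\]

\begin{defn}
A \emph{Frobenius relation} consists of such bundles and a subbundle $R\subset E$. Its \emph{fixed locus} is the derived intersection $Z=R\times_E\Delta$.
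\end{defn}

Thus $Z$ is the derived zero locus of $\tau v-v'\colon R\to V'$, and also of $\Delta\to E/R$. The \emph{dual relation} has $V_i^\vee=V_i^*$, and $R^\vee$ is the annihilator of $R$ for the pairing
\[
(x,y)=\pr{v,\xi}-\pr{v',\xi'},\qquad x=(v,v')\in E,\quad y=(\xi,\xi')\in E^\vee .
\]
Put $\pr{x,y}_0=\pr{v_0,\xi_0}$. For $y=(\xi,\tau\xi)\in\Delta^\vee$ we have
\begin{equation}\label{eq:key}
(x,y)=\wp\pr{x,y}_0+\pr{\tau v-v',\tau\xi}.
\end{equation}
Over an algebraically closed field, $\xi\mapsto\pr{s,\tau\xi}$ is congruent modulo $\wp$ to a linear form, which is nonzero if $s\ne0$. So Lemma \ref{lem:red} applies to both projections of $R\times\Delta^\vee$, and gives isomorphisms
\[
\CH(Z)\xrightarrow{\sim}C\bigl(R\times\Delta^\vee,(x,y)\bigr)\xleftarrow{\sim}\CH(Z^\vee).
\]

\begin{defn}
The \emph{Fourier transform} is the isomorphism $\FT\colon\CH(Z)\to\CH(Z^\vee)$ determined by
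\begin{equation}\label{eq:FT}
[\alpha\times\Delta^\vee;\pr{x,y}_0]=[R\times\FT\alpha;0].
\end{equation}
\end{defn}

Translation $t_z$ by a section $z$ of $Z$ changes $(x,y)$ by $\wp\pr{z,y}_0$. Applying it to \eqref{eq:FT} gives
\begin{equation}\label{eq:transl}
\FT(t_{z*}\alpha)=\psi(\pr{z,-}_0)\FT\alpha .
\end{equation}

A morphism $j$ of relations is a collection of linear maps on $V_0,\dots,V_{r-1}$ that respects the subbundles $R$. If these maps are subbundle inclusions, then $j$ induces a closed embedding of fixed loci. If they are surjective, it induces a quasi-smooth map, as one sees from the presentation $\Delta\to E/R$.

\begin{prop}\label{prop:push}
In the injective case $\FT\circ j_*\doteq(j^\vee)^!\circ\FT$. In the surjective case $\FT\circ j^!\doteq j^\vee_*\circ\FT$.
\end{prop}

\begin{proof}
Index the source by $1$ and the target by $2$, and put $\beta=\FT\alpha$.

In the injective case, pull \eqref{eq:FT} back along $\Delta_2^\vee\to\Delta_1^\vee$ and push it forward along $R_1\subset R_2$. This gives
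\[
[j_*\alpha\times\Delta_2^\vee;\pr{x,y}_0]=[R_1\times\tilde\beta;0],
\]
where $\tilde\beta$ is the pullback of $\beta$ to the preimage $Y\subset\Delta_2^\vee$ of $Z_1^\vee$. On $R_2\times Y$ the function $(x,y)$ is given by a section $s\colon Y\to(R_2/R_1)^*$, and $s^!\tilde\beta=(j^\vee)^!\beta$. Apply Corollary \ref{cor:sign} to $R_2/R_1$ and pull back to $R_2$.

In the surjective case, pull \eqref{eq:FT} back along the quasi-smooth map $g\colon R_1\to R_2$ and push it forward along $\Delta_2^\vee\subset\Delta_1^\vee$. This gives
\[
[g^!\alpha\times\Delta_2^\vee;\pr{x,y}_0]=[R_1\times j^\vee_*\beta;0].
\]
On $g^{-1}(Z_2)$ the section $s=\tau v-v'$ takes values in the kernel of $j$ on $V'$, and $s^!g^!\alpha=j^!\alpha$. In view of \eqref{eq:key}, the second form of Corollary \ref{cor:sign}, applied to $\Delta_1^\vee/\Delta_2^\vee$, finishes the proof.
\end{proof}

\begin{example}\label{ex:etale}
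Let $T$ be a geometric point and let $R$ be the graph of isomorphisms $V_{i-1}\to V_i$. By Lang's theorem, $Z$ and $Z^\vee$ are finite $k$-vector spaces in duality. Proposition \ref{prop:push} for $0\to V$ gives $\FT\delta_0\doteq1$. By \eqref{eq:transl}, $\FT$ is a nonzero multiple of the finite Fourier transform.
\end{example}

\subsection{The Gauss identity}
Suppose that each $V_i$ has a quadratic form $Q_i$ with perfect polar form, and that $Q_r=\Frob^*Q_0$. Let $Q_E$ be the form on $V$ minus the form on $V'$. Assume that $R=R^\perp$ and $Q_E|_R=0$. The relation is then self-dual. We view $Q_0$ as a function on $E$. On $\Delta$ we have $Q_E=\wp(Q_0)$, so $Q_0$ is $k$-valued on $Z$. Let $\mu$ be multiplication by $\psi(Q_0)$ on $\CH(Z)$.

\begin{prop}\label{prop:Gauss}
We have $\FT\circ\mu\circ\FT\doteq\mu^{-1}\circ\FT\circ[-1]^*\circ\mu^{-1}$.
\end{prop}

\begin{proof}
Let $\alpha\in\CH(Z)$, $\gamma=\FT\alpha$ and $\beta=\FT\mu\gamma$. We work on $R\times\Delta\times E$, with coordinates $(x,y,z)$ and the function
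\[
f=Q_E(z)+(z,x+y).
\]
Where $z\in\Delta$, we have $f=(x,z)+\wp(Q_0(z)+\pr{z,y}_0)$. So \eqref{eq:FT} in the variables $(x,z)$ gives
\[
[\alpha\times\Delta\times\Delta;\,Q_0(z)+\pr{z,x+y}_0]=[R\times\Delta\times\mu\gamma;\,\pr{z,y}_0].
\]
Where $z\in R$, we have $f=(z,y)$. So \eqref{eq:FT} in the variables $(z,y)$ identifies the right side with $[R\times\beta\times R;0]$.

Now substitute $z'=z+x+y$. This preserves the classes $\alpha\times\Delta\times\Delta$ and $R\times\beta\times R$, because $Z$ lies in both $\Delta$ and $R$. Moreover
\[
f+\wp(Q_0(y))=Q_E(z')-(x,y),\qquad Q_0(z)+\pr{z,x+y}_0+Q_0(y)=Q_0(z')-Q_0(x)-\pr{x,y}_0 .
\]
The equality just obtained therefore reads
\[
[\mu^{-1}\alpha\times\Delta;-\pr{x,y}_0]\times[\Delta;Q_0]=[R\times\mu\beta;0]\times[R;0].
\]
Lemma \ref{lem:red} applies to $(E,Q_E)$ along $E\to E/R$, since $R=R^\perp$. It also applies along $E\to E/\Delta=V'$, by \eqref{eq:key}. So Lemma \ref{lem:two} lets us cancel the last factors up to a scalar. Replacing $x$ by $-x$ gives $\FT[-1]^*\mu^{-1}\alpha\doteq\mu\beta$.
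\end{proof}

\subsection{The Poisson formula}\label{ss:Poisson}
Return to an arbitrary Frobenius relation. Let $I_i\subset V_i$ be subbundles with $I_r=\Frob^*I_0$. They define $I'\subset V'$, $I_E\subset E$ and $I_\Delta\subset\Delta$. Their annihilators define $I_E^\vee$ and $I_\Delta^\vee$. Assume:
\begin{enumerate}
\item[(P1)] $R+I_E$ is a subbundle of $E$. Hence $I_R=R\cap I_E$ and $I_R^\vee=R^\vee\cap I_E^\vee$ are subbundles.
\item[(P2)] The map $\partial(v,v')=(v_0,v_1-v_1',\dots,v_{r-1}-v'_{r-1})$ is injective on every fiber of $I_R$ and of $I_R^\vee$.
\end{enumerate}
Put $\cZ=I_R\times_{I_E}I_\Delta$, with maps $\iota\colon\cZ\to Z$ and $\pi\colon\cZ\to T$. Define $\cZ^\vee$ in the same way.

\begin{prop}\label{prop:Poisson}
The maps $\pi,\pi^\vee$ are finite, the maps $\iota,\iota^\vee$ are quasi-smooth, and
\[
\pi^\vee_*\circ(\iota^\vee)^!\circ\FT\doteq\pi_*\circ\iota^!.
\]
\end{prop}

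\begin{proof}
\emph{Step 1: geometry.} Work locally on $T$. By (P2), all coordinates on $\cZ$ are linear combinations of the coordinates of $v_0$. The equation $v_0^{(q)}=v_r'$ then shows that $\pi$ is finite. The same applies to $\pi^\vee$.

Consider the additive maps
\[
s\colon R\to V'/I',\quad x\mapsto\tau v-v',\qquad\qquad s^\vee\colon\Delta^\vee\to I_R^*,\quad y\mapsto(-,y).
\]
On each fiber, the cokernels of their differentials are dual to $\ker(\partial|_{I_R^\vee})$ and $\ker(\partial|_{I_R})$. So both maps are smooth, and their kernels $Y\subset R$ and $Y^\vee\subset\Delta^\vee$ are smooth over $T$. These kernels contain $I_R$ and $I_\Delta^\vee$ respectively.

Now $Z$ is the derived zero locus of $Y\to I'$, and $\cZ$ is that of its restriction to $I_R$. Hence $\iota$ is a derived base change of the regular embedding $I_R\subset Y$. Using $Y^\vee\to I_E^\vee/I_R^\vee$, we see likewise that $\iota^\vee$ is a derived base change of $I_\Delta^\vee\subset Y^\vee$.

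\emph{Step 2: a symmetric expression.} We use the function $(x,y)$ throughout. Apply Lemma \ref{lem:red} to the translations by $I_\Delta^\vee$ and by $I_R$, in either order. It shows that all four inclusions
\[
Y\times Y^\vee\ \subset\ Y\times\Delta^\vee,\ R\times Y^\vee\ \subset\ R\times\Delta^\vee
\]
induce isomorphisms on twisted Chow groups. Let $\gamma$ be the class on $Y\times Y^\vee$ corresponding to \eqref{eq:FT}, and let $\theta\in\CH(T)$ be its pullback along the zero section. We compare both sides of the formula with $\theta$.

\emph{Step 3: the right side.} On $Y\times\Delta^\vee$ we have $\gamma=[\alpha\times\Delta^\vee;\pr{x,y}_0]$. Pull this back along $I_R\subset Y$. Since $(x,y)$ vanishes on $I_R\times Y^\vee$, the result has the form
\begin{equation}\label{eq:half}
[\alpha_1\times\Delta^\vee;\pr{x,y}_0]=[I_R\times\beta_1;0]\quad\text{on }I_R\times\Delta^\vee ,
\end{equation}
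where $\alpha_1=\iota^!\alpha$, $\beta_1\in\CH(Y^\vee)$ and $0^!\beta_1=\theta$.

By Lemma \ref{lem:red}, equation \eqref{eq:half} assigns a unique $\beta_1$ to every $\alpha_1\in\CH(\cZ)$. We claim that $0^!\beta_1\doteq\pi_*\alpha_1$ for all $\alpha_1$. Both sides commute with proper pushforward in the base. After the finite base change $\cZ\to T$, we may therefore assume that $\alpha_1=z_*\alpha_0$ for a section $z$ of $\cZ$ and some $\alpha_0\in\CH(T)$. As in \eqref{eq:transl}, translation by $z$ multiplies $\beta_1$ by the locally constant function $\psi(\pr{z,-}_0)$, which is $1$ on the zero section. So we may take $z=0$. Corollary \ref{cor:sign} for $s^\vee$ then gives $\beta_1\doteq\alpha_0\times Y^\vee$, and the claim follows.

\emph{Step 4: the left side.} On $R\times Y^\vee$ we have $\gamma=[R\times\FT\alpha;0]$. Pulling back along $I_\Delta^\vee\subset Y^\vee$ gives
\[
[R\times\beta_2;0]=[\alpha_2\times I_\Delta^\vee;\pr{x,y}_0]\quad\text{on }R\times I_\Delta^\vee ,
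\]
where $\beta_2=(\iota^\vee)^!\FT\alpha$, $\alpha_2\in\CH(Y)$ and $0^!\alpha_2=\theta$. Repeat Step 3 with the base change $\cZ^\vee\to T$. Translation by a section $z$ of $\cZ^\vee$ multiplies $\alpha_2$ by $\psi(-\pr{-,z}_0)$, so again we reduce to $z=0$. There \eqref{eq:key} and the second form of Corollary \ref{cor:sign}, applied to $s$, give $0^!\alpha_2\doteq\pi^\vee_*\beta_2$.
\end{proof}

\section{The Weil representation on Chow groups}\label{sec:Weil}

\subsection{Hermitian shtukas}
For a vector bundle $\cM$ on $X'_T$, write $\cM^\vee=\cM^*\otimes\omega_{X'}$ and ${}^\tau\cM=(\mathrm{id}\times\Frob_T)^*\cM$. A \emph{meromorphic map} from $\cM$ to $\cM'$ is a map $\cM\to\cM'(D)$ for some divisor $D$ on $X$. So its poles do not move with $T$. A \emph{lattice} in $\cM$ is a vector bundle with a meromorphic isomorphism to $\cM$. If $\cA\subset\cA'$ are lattices, then $\cA'/\cA$ is finite and flat over $T$. We identify it with its direct image, a vector bundle on $T$.

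\begin{defn}\label{def:shtuka}
A \emph{Hermitian shtuka} of rank $n$ over $T$ consists of the following data.
\begin{enumerate}
\item Rank $n$ bundles $\cF_0,\dots,\cF_r$ on $X'_T$ with Hermitian meromorphic isomorphisms $h_i$ from $\cF_i$ to $\sigma^*\cF_i^\vee$, such that $(\cF_r,h_r)={}^\tau(\cF_0,h_0)$.
\item For $1\le i\le r$, a rank $n$ subbundle $\cR_i$ of some lattice in $\cF_{i-1}\oplus\cF_i$, isotropic for $h_{i-1}\oplus-h_i$. On each geometric fiber, both projections of $\cR_i$ must be generically isomorphisms.
\end{enumerate}
\end{defn}

\begin{example}
For $\Sht^r_{U(n),\fL}$, choose a rational trivialization of $\fL$ and take $\cR_i=\cF^\flat_{i-1/2}$, the intersection of $\cF_{i-1}$ and $\cF_i$.

More generally, let $T$ be of finite type, with data (1). Suppose given maps of rank $n$ bundles $\cF_{i-1}\leftarrow\cF^\flat\to\cF_i$ that respect the forms and are generically isomorphisms on fibers. It is enough that $\cF^\flat$ be a subbundle of the sum away from some divisor $D$ on $X$. Indeed, after enlarging $D$, the sum is an extension of $\sigma^*\cF^{\flat\vee}$ by $\cF^\flat$ away from $D$. For large $e$ its class comes from $\mathrm{Ext}^1(\sigma^*\cF^{\flat\vee},\cF^\flat(eD))$, and this extension is the required lattice. Thus minuscule modifications of any signature are allowed, with no condition at a finite set of bad places.

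Any stack mapping to one of these, such as an integral model with deeper level, inherits a Hermitian shtuka.
\end{example}

For $x,y\in\cF_i^m$ let $h(x,y)$ be the Gram matrix, so that $h(xc,yc)=c^*h(x,y)c$. For ad\`elic sections and $b\in\Herm_m(\A)$, put
\[
\pr{x,y}=\sum_{v'\in|X'|}\Res_{v'}\tr h(x,y),\qquad Q_b(x)=\sum_{v\in|X|}\Res_v\tr\bigl(b\,h(x,x)\bigr).
\]
The polar form of $Q_b$ is $\pr{x,yb}$.

\subsection{Windows}\label{ss:windows}
Put $\cM=\bigoplus_{i=1}^r(\cF_{i-1}\oplus\cF_i)^m$, with the form $\bigoplus(h_{i-1}\oplus-h_i)$, and put $\cR=\bigoplus_i\cR_i^m$. A lattice $\cA$ in $\cM$ is \emph{diagonal} if $\cA=\bigoplus_i(\cA_{i-1}\oplus\cA_i)$ for lattices $\cA_i$ in $\cF_i^m$ with $\cA_r={}^\tau\cA_0$. A lattice $\cN$ is \emph{adapted} if some lattice $\cR_\cN$ in $\cR$ is a subbundle of $\cN$. Lattices of both kinds exist. Both kinds are stable under twisting by divisors on $X$ and under passage to the dual lattice $(-)^\perp$.

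\begin{defn}
A \emph{window} is a chain $\lambda=(\cA\subset\cN\subset\cN'\subset\cA')$ with $\cA,\cA'$ diagonal and $\cN,\cN'$ adapted. Its Frobenius relation is
\[
V_i=\cA_i'/\cA_i,\qquad E=\cA'/\cA,\qquad R=(\cR_{\cN'}+\cN)/\cA .
\]
We write $Z_\lambda$ for the fixed locus.
\end{defn}

Here $R$ is a subbundle, because $\cN'/(\cR_{\cN'}+\cN)$ is the quotient of $\cN'/\cR_{\cN'}$ by the lattice $\cN/\cR_\cN$. Since $\cR$ is Lagrangian, $(\cR_{\cN'}+\cN)^\perp=\cR_{\cN^\perp}+\cN'^\perp$. So the residue pairing identifies the dual relation with the relation of
\[
\lambda^\vee=(\cA'^\perp\subset\cN'^\perp\subset\cN^\perp\subset\cA^\perp).
\]

Windows form a directed set, in which one moves up by shrinking $(\cA,\cN)$ and enlarging $(\cN',\cA')$. Shrinking gives a surjective morphism of relations, and hence a Gysin pullback. Enlarging gives an injective morphism, and hence a pushforward. The cokernels of an enlargement on $V_i$ and on $R$ do not depend on $(\cA,\cN)$. So the two operations form derived Cartesian squares of fixed loci, and they commute. We define
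\[
\sS(T)=\varinjlim_\lambda\CH(Z_\lambda).
\]

\subsection{Good points}\label{ss:good}
At a geometric point $t$ of $T$, the $\cR_i$ compose to a generic isomorphism from $\cF_0$ to ${}^\tau\cF_0$. We call $t$ \emph{good} if, for some lattice in $\cF_{0,t}$, this map is an isomorphism above every closed point of $X$. By Lang's theorem, the invariant ad\`elic sections then form a free Hermitian $\A'$-module $\VV$ of rank $n$.

Each compact open $\widehat\cO_{X'}$-submodule $L\subset\VV^m$ defines a lattice $\cA_L$ over $t$ that is both diagonal and adapted. The windows $(\cA_L,\cA_L,\cA_{L'},\cA_{L'})$ are cofinal over $t$. Their relations are as in Example \ref{ex:etale}, with fixed locus $L'/L$. Hence
\[
\sS(t)=\cS(\VV^m).
\]
The windows coming from $T$ are also cofinal over $t$.

The Weil representation of $G(\A)$ on this space is given by
\begin{equation}\label{eq:classical}
\begin{gathered}
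\omega(\mm(c))\phi(x)=\chi(\det c)|\det c|_{\A'}^{n/2}\phi(xc),\qquad\omega(\nn(b))\phi=\psi(Q_b)\phi,\\
\omega(\ww)\phi(y)=\gamma(Q_1)^{-1}\int\phi(x)\psi(\pr{x,y})\,dx ,
\end{gathered}
\end{equation}
where $\gamma$ is the Weil index and $dx$ is self-dual \cite{Weil,Kudla}. This is valid in every characteristic. Indeed, the relation \eqref{eq:braid} below reduces to Weil's formula for the Fourier transform of $\psi(Q_b)$ and the identity $\gamma(Q_b)=\eta(\det b)^n\gamma(Q_1)$. The latter follows by diagonalizing the local forms, because the norm form of a quaternion division algebra has index $-1$ \cite[Proposition 4]{Weil}.

\subsection{Proof of Theorem \ref{thm:main}(1)}
Fix a good point $t$. We only use windows for which $\CH(Z_{\lambda,t})\to\sS(t)$ is nonzero. These are cofinal. Since $T$ is connected, the scalar in an identity $\doteq$ between the operators below is a constant, and it can be computed at $t$.

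\emph{Step 1: the parabolic.} An element $c\in\GL_m(\A')$ carries $\lambda$ to a window $\lambda c$ and identifies their relations. Near each place this is right multiplication by a rational matrix close to $c$. Let $\rho(c)\colon\CH(Z_{\lambda c})\to\CH(Z_\lambda)$ be the pullback.

Let $b\in\Herm_m(\A)$. Once $(\cA,\cN)$ is small enough relative to $(\cN',\cA')$, the form $Q_b$ descends to each $V_i$, and the resulting form on $E$ vanishes on $R$. Then $Q_b(v_0)$ is $k$-valued on $Z_\lambda$. Let $\mu_b$ be multiplication by $\psi(Q_b(v_0))$.

These operators pass to $\sS(T)$ and satisfy $\rho(c)\mu_b=\mu_{cbc^*}\rho(c)$. So $P(\A)$ acts by
\[
\omega(\mm(c))=\chi(\det c)|\det c|_{\A'}^{n/2}\rho(c),\qquad\omega(\nn(b))=\mu_b .
\]

\emph{Step 2: the Weyl element.} By Proposition \ref{prop:push}, the maps $\FT\colon\CH(Z_\lambda)\to\CH(Z_{\lambda^\vee})$ commute with the transition maps up to scalars. By the same proposition over $t$ and Example \ref{ex:etale}, exactly one multiple of each is compatible at $t$ with $\omega(\ww)$ in \eqref{eq:classical}. These multiples commute exactly with the transition maps, as we see at $t$. They define an automorphism $\omega(\ww)$ of $\sS(T)$.

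\emph{Step 3: relations.} We claim that the operators respect the identities $\mm(c)\ww=\ww\,\mm(c^{*-1})$ and
\begin{equation}\label{eq:braid}
\ww\,\nn(b)\,\ww=\nn(-b^{-1})\,\ww\,\mm(-b)\,\nn(-b^{-1}),\qquad b\in\Herm_m(\A)\cap\GL_m(\A').
\end{equation}
Both hold at $t$, so it suffices to prove them up to a scalar on a cofinal set of windows. The first follows by transport of structure.

For the second, take $\cN$ so small that $\cN b\subset\cN^\perp$ and $Q_b$ vanishes on $\cN$. Take a diagonal $\cA\subset\cN$, and put $\cN'=\cN^\perp b^{-1}$ and $\cA'=\cA^\perp b^{-1}$. These windows are cofinal. The forms $Q_b$ make their relations self-dual, with Fourier transform $\rho(b)\FT$. Proposition \ref{prop:Gauss} gives
\[
\rho(b)\FT\mu_b\,\rho(b)\FT\doteq\mu_{-b}\,\rho(b)\FT\rho(-1)\mu_{-b}.
\]
Multiply by $\rho(b)^{-1}$ on the left and by $\rho(b)$ on the right. Since $\rho(b)\FT\rho(b)\doteq\FT$, we obtain
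\[
\FT\mu_b\FT\doteq\mu_{-b^{-1}}\FT\rho(-b)\mu_{-b^{-1}},
\]
as required.

\emph{Step 4: the whole group.} Define $\omega$ on $\Omega=N(\A)\ww P(\A)$ by multiplying the operators. Step 3 shows that $\omega(g_1g_2)=\omega(g_1)\omega(g_2)$ whenever $g_1,g_2,g_1g_2\in\Omega$. By \cite[no.~42, Lemme 6]{Weil}, such a map extends uniquely to a homomorphism, provided that $\Omega^{-1}\cap\Omega g_1\cap\Omega g_2\cap\Omega g_3$ is nonempty for all $g_1,g_2,g_3$.

Here $\Omega^{-1}=\Omega$. For a given $g$, the element $\ww\,\nn(b)g$ lies in $\Omega$ when a certain polynomial in $b$, of degree at most $2m$, takes an invertible value. Since the big cell is dense, this polynomial is nonzero over each $F_v$ and modulo almost all $v$. A product of four such polynomials takes a nonzero value on $\Herm_m(F_v)$. It takes a unit value at an integral point once the residue field is large. This verifies Weil's condition.

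\emph{Step 5: smoothness.} Each vector is fixed by open subgroups of $M(\A)$ and $N(\A)$. By conjugation it is fixed by an open subgroup of $N^-(\A)$. The argument of Step 4 shows that $G(\cO_v)=N(\cO_v)N^-(\cO_v)P(\cO_v)$ for almost all $v$. At the other places, $N^-MN$ is open in $G$. So these three subgroups generate an open subgroup of $G(\A)$. \qed

\section{Proof of modularity}\label{sec:mod}

\subsection{The theta functional}\label{ss:theta}
For a window $\lambda$, define the \emph{derived special cycle}
\[
\cZ_\lambda=R\Gamma(\cR_{\cN'})\times_{R\Gamma(\cA')}R\Gamma\Bigl(\bigoplus_{i<r}\cA_i'\Bigr).
\]
Here $R\Gamma$ denotes the total space of the derived direct image to $T$, and the second map is the graph of $\tau$. A point of $\cZ_\lambda$ is a chain of sections $t_i$ of $\cA_i'$, related by $\cR_{\cN'}$, with $t_r={}^\tau t_0$. Its Gram matrix $a=h(t_i,t_i)$ is independent of $i$ and fixed by Frobenius. So
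\[
\cZ_\lambda=\coprod_{a\in\Herm_m(F)\otimes\omega_F}\cZ_\lambda(a).
\]

Reduction modulo $\cA$ gives $\iota\colon\cZ_\lambda\to Z_\lambda$. Its relative tangent complex is the derived direct image of
\[
\Bigl[\bigoplus_{i<r}\cA_i\longrightarrow\cN/\cR_\cN\Bigr],
\]
placed in degrees $0$ and $1$. The arrow is induced by the differential of the graph of $\tau$. Generically on each fiber it is triangular with invertible diagonal entries. Its cokernel is therefore finite flat over $T$, and $\iota$ is quasi-smooth. The map $\pi\colon\cZ_\lambda\to T$ is finite by Lemma \ref{lem:large} below, since locally on $T$ it embeds as a closed substack in the special cycle of a large window.

For $\alpha\in\CH(Z_\lambda)$, let $\Theta_a(\alpha)$ be the part of $\iota^!\alpha$ on $\cZ_\lambda(a)$, and put $\Theta(\alpha)=\pi_*\iota^!\alpha$. Shrinking $(\cA,\cN)$ does not change $\cZ_\lambda$. Enlarging $(\cN',\cA')$ gives a derived Cartesian square of the maps $\iota$. So we obtain maps
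\[
\Theta_a\colon\sS(T)\to\varinjlim_\lambda\CH(\cZ_\lambda(a)),\qquad\Theta=\sum_a\pi_*\Theta_a\colon\sS(T)\to\CH(T).
\]
The sum is finite on each quasi-compact open. By construction,
\begin{equation}\label{eq:coeff}
\Theta_a(\omega(\nn(b))\Phi)=\psi(\pr{b,a})\Theta_a(\Phi),\qquad\pr{b,a}=\sum_v\Res_v\tr(ba).
\end{equation}

Call $\lambda$ \emph{large} if $\cR_{\cN'}$ and $\cR_{\cN^\perp}$ have no $H^1$ on any fiber. Over a quasi-compact base, large windows are cofinal.

\begin{lemma}\label{lem:large}
If $\lambda$ is large, then $I_i=H^0(\cA_i')\subset V_i$ satisfies (P1) and (P2). The resulting stacks $\cZ$ and $\cZ^\vee$ are $\cZ_\lambda$ and $\cZ_{\lambda^\vee}$.
\end{lemma}

\begin{proof}
On each fiber, $\cR_{\cN'}\to\cA_i'$ is generically surjective, so $H^1(\cA_i')=0$. Dually, $H^0(\cA_i)=0$. Hence $I_i$ is a subbundle of $V_i$ with quotient $H^1(\cA_i)$. By Serre duality its annihilator is $H^0(\cA_i^\perp)$.

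Serre duality also gives $H^0(\cN/\cR_\cN)=0$. So on every fiber
\[
R\cap I_E=H^0(\cR_{\cN'}+\cN)=H^0(\cR_{\cN'}),
\]
and likewise for $\lambda^\vee$. This proves (P1) and the last assertion. For (P2), note that a chain of sections related by the $\cR_i$ vanishes if its first term does.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
The functional $\Theta$ is invariant under $N(F)$, by \eqref{eq:coeff} and the residue theorem. It is invariant under $M(F)$, by transport of structure and the product formula.

By Lemma \ref{lem:large} and Proposition \ref{prop:Poisson}, applied over each quasi-compact open of $T$, the operator $\omega(\ww)$ preserves $\ker\Theta$. Apply this to $\omega(u)\Phi-\Phi$ with $u\in N(F)$. It follows that $\Theta$ is invariant under $\ww u\ww^{-1}$. The groups $P(F)$ and $N^-(F)$ generate $G(F)$, so $\Theta$ is $G(F)$-invariant. The assertion about the Fourier expansion is \eqref{eq:coeff}.
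\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:level}]
Take $t$ to be the geometric generic point. Restriction to the fiber at $t$ commutes with pushforwards and Gysin pullbacks, and hence with $\omega$. A vector of $\sS(t)^\Pi$ is represented by a cycle on some $Z_{\lambda,t}$. After averaging over its finite Galois orbit, this cycle is defined over the generic point of $T$. Its closure in $Z_\lambda$ is a preimage.
\end{proof}

\subsection{The unramified series}\label{ss:unram}
From now on $X'\to X$ is \'etale and $T$ lies over $S=\Sht^r_{U(n),\fL}$. We view $\fL$ as a fractional ideal. The leg map $S\to X'^r$ is smooth of relative dimension $r(n-1)$; the proof in \cite[Lemma 6.9]{FYZ1} works in every characteristic. So the generic point of each component of $S$ is good.

A lattice $\cE\subset F'^m$ gives a lattice $\cA_\cE$ with $i$th term $\cE^*\otimes\cF_i$, which is both diagonal and adapted. The \emph{standard windows} $(\cA_{\cE_1},\cA_{\cE_1},\cA_\cE,\cA_\cE)$, for $\cE\subset\cE_1$, are cofinal. For these, $R$ and $V$ have the same rank. So the transition maps and $\FT$ preserve the dimension of cycles, which defines the subrepresentations $\sS_j(T)$. The stack $\cZ_\lambda$ is the derived special cycle $\cZ^r_\cE$ of \cite{FYZ2}, pulled back to $T$, and $\Theta$ lowers dimension by $rm$.

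Where the legs and their conjugates avoid the support of $\cE_1/\cE$, the map $Z_\lambda\to T$ is finite \'etale. There a locally constant function $\phi$ on $Z_\lambda$ defines a class $\phi\cdot[Z_\lambda]$. Its image under $\Theta_a$ is the virtual class of $\cZ^r_\cE(a)$ weighted by $\phi\circ\iota$. This is the \emph{$\phi$-weighted special cycle}.

\begin{proof}[Proof of Corollary \ref{cor:FYZ}]
The case $r=0$ is classical. For $r\ge1$, let $T$ be a component of $S$. If $\cE_1=\cE$ then $Z_\lambda=T$, and we let $\Phi_\cE\in\sS_{rn}(T)$ be its fundamental class. Then $\Theta_a(\Phi_\cE)$ is the derived fundamental class of $\cZ^r_\cE(a)$. For odd $q$ this is the class in the Modularity Conjecture, by \cite[Theorem 6.6]{FYZ2}.

Put $\Phi_0=\Phi_{\cO^m}$. It is fixed by $M(\widehat\cO)$, and by $\nn(b)$ when $b$ has entries in $\fL^{-1}\widehat\cO_{X'}$. The vector $\omega(\ww)\Phi_0$ is a multiple of $\Phi_{\fL\cO^m}$, which is fixed by $\nn(b)$ when $b$ has entries in $\fL\widehat\cO_{X'}$. Let $K_\fL$ be the hyperspecial subgroup stabilizing $\widehat\cO_{X'}^m\oplus\fL\widehat\cO_{X'}^m$. At each place it is generated by its intersections with $M$, $N$ and $N^-$. Since $\omega$ is smooth, $K_\fL$ fixes $\Phi_0$.

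The set $P(F)\backslash G(\A)/K_\fL$ classifies the pairs $(\cG,\cE)$ of an $\fL$-valued skew-Hermitian bundle and a Lagrangian subbundle. Forgetting $\cE$ is the passage to $G(F)$-cosets. For $g=\nn(b)\mm(c)$ we have $\cE=c\,\cO^m$, and $b$ represents the extension class of $\cG$. Then
\[
\vartheta(g,\Phi_0)=\chi(\det\cE)\,q^{n\deg\cE/2}\sum_a\psi(\pr{b,a})\,\pi_*[\cZ^r_\cE(a)].
\]
Up to the constant $q^{-n(\deg\fL+\deg\omega_X)/2}$, this is the higher theta series at $(\cG,\cE)$. By Theorem \ref{thm:main}, it depends only on $\cG$.
\end{proof}

\section{Canonical extensions in low corank}

\subsection{Dimension bounds}
Let $D$ be an effective divisor on $X$, with preimage $D'$ in $X'$. Let $Z\to S$ classify the compatible maps
\[
t_i\colon\cO_{D'}^m\to\cF_i|_{D'},\qquad t_{i-1/2}\colon\cO_{D'}^m\to\cF^\flat_{i-1/2}|_{D'},\qquad t_r={}^\tau t_0 .
\]
For a cofinal set of standard windows, $Z_\lambda$ has this form.

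\begin{prop}\label{prop:dim}
Assume that $m\le n/2$.
\begin{enumerate}
\item The locus in $Z$ where some leg lies in $D'$ has dimension less than $rn$.
\item Let $\det a\ne0$, and let $D$ contain the places where $a$ is not perfect on $\cE$. The locus in $\cZ^r_\cE(a)$ where some leg lies in $D'$ has dimension less than $r(n-m)$. Its complement is smooth of dimension $r(n-m)$.
\end{enumerate}
\end{prop}

\begin{proof}
We work over $\bar k$ and begin with (1).

\emph{Step 1: types.} At a point of $D'$, let $\varpi$ be a uniformizer and let $e$ be the multiplicity of $D'$. Let $Y$ be a smooth dense open of a reduced component of the locus. Shrinking $Y$, we may assume that each leg $x_i$ either avoids $D'$ or is constant in $D'$. We may also assume that the maps $\varpi^ct_i$ and $\varpi^ct_{i-1/2}$ have constant rank at each point of $D'$, for all $c$.

Let $M_i$ and $M_{i-1/2}$ be the images of $t_i$ and $t_{i-1/2}$. Each stalk of these modules has a Young diagram with at most $m$ rows. The $c$th column of the diagram of $M$ has length $\dim\soc(\varpi^{c-1}M)$.

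The surjections $M_{i-1}\leftarrow M_{i-1/2}\to M_i$ have kernels of length at most one, supported at $x_i$ and $\sigma x_i$ respectively. If the first kernel is nonzero, let $\alpha_i$ be the row from which a box is removed. Define $\beta_i$ in the same way for the second. Since $M_r={}^\tau M_0$, the total length of the $j$th rows is the same for $M_0$ and $M_r$. Hence the multisets $\{\alpha_i\}$ and $\{\beta_i\}$ are equal.

\emph{Step 2: tangent spaces.} A tangent vector to $Y$ induces the trivial deformation of the Frobenius pullback $(\cF_r,t_r)$. Filter the tangent space by requiring in turn that the steps $r,r-1,\dots,1$ be undeformed. Let $d_i$ be the dimension of the graded piece for step $i$, on which $(\cF_i,t_i)$ is fixed. Then $\dim Y=\sum d_i$.

Step $i$ consists of the leg, the hyperplane $H\subset\cF_{i,\sigma x_i}$ defining $\cF^\flat=\cF^\flat_{i-1/2}$, and a lift $t_{i-1/2}$ of $t_i$. If the leg avoids $D'$, the lift is unique and $d_i\le n$. Otherwise the leg is fixed, and for given $H$ the lifts differ by maps $\cO_{D'}^m\to\varpi^e\cF_i/\varpi^e\cF^\flat$. These maps form a space of dimension $m$. We claim that in this case
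\begin{equation}\label{eq:bounds}
d_i\le\begin{cases}\alpha_i-1+m&\text{if $\alpha_i$ is defined,}\\ n-\beta_i+m&\text{if $\beta_i$ is defined,}\\ n-1&\text{if $\beta_i$ is not defined.}\end{cases}
\end{equation}
We check the required inclusions on geometric points. They then hold identically on $Y$, because $Y$ is reduced and the ranks are constant.

Suppose that $\alpha_i$ is defined, with its box in column $c$. At $x_i$ we have $M_{i-1/2}=M_i$, and the kernel of the map to $M_{i-1}$ is the line $\varpi^{e-1}H^\perp$. This line lies in $\soc(\varpi^{c-1}M_i)$, which has dimension $\alpha_i$. This gives the first bound.

Next work at $\sigma x_i$. We show that if $\varpi^cM_{i-1/2}\to M_i$ is injective, then $\soc(\varpi^{c-1}M_i)\subset\varpi^{e-1}H$. Let $z\in\varpi^{c-1}M_{i-1/2}$ map to $\varpi^{e-1}u$ with $u\in\cF_i$. Then $\varpi z$ is the class of $\varpi^eu$ modulo $\varpi^e\cF^\flat$. It maps to zero in $M_i$, so it is zero. Hence $u\in\cF^\flat$.

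If $\beta_i$ is defined, take $c$ to be the column of its box. Then $H$ contains a fixed space of dimension $\beta_i-1$, which gives the second bound. If $\beta_i$ is not defined, take $c=1$. Then $H$ contains a fixed space of dimension $\delta=\dim\soc(M_{i,\sigma x_i})$. In this case the lift factors through $M_i$, so it varies in a space of dimension $\delta$. This gives the third bound.

\emph{Step 3: summation.} Put $\epsilon(j)=j-(n+1)/2$, so that $\epsilon(j)<0$ for $j\le m$. We have $m+(n-1)/2\le n-1/2$. So for each leg in $D'$, \eqref{eq:bounds} implies
\[
d_i\le n-\tfrac12+\epsilon(\alpha_i)-\epsilon(\beta_i),
\]
where undefined terms are omitted. By Step 1 the terms $\epsilon$ cancel in the sum over $i$. Hence $\dim Y<rn$.

For (2), increase the multiplicities of $D$ until every diagram has exactly $m$ rows. This is possible because $\det a$ bounds the elementary divisors of the maps $t_i\colon\cE\to\cF_i$. Now $t_{i-1/2}$ is determined by $t_i$, and $\delta=m$. So each bound in \eqref{eq:bounds} drops by $m$. Away from $D'$, the hyperplane $H$ must contain the image of $t_i$, which has rank $m$; so $d_i\le n-m$. Step 3 gives the first assertion. Where all legs avoid $D'$, the same count bounds the tangent spaces of $\cZ^r_\cE(a)$ itself by its virtual dimension $r(n-m)$. This proves smoothness.
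\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}(1)]
The dimension bounds persist under the quasi-finite base change $T\to S$. Where the legs avoid $D'$, the map $Z_\lambda\to T$ is finite \'etale. By Proposition \ref{prop:dim}(1), $Z_\lambda$ therefore has dimension $rn$, and its components of that dimension are exactly those dominating $T$. So $\CH_{rn}(Z_\lambda)$ is the space of $\Pi$-invariant functions on the finite set $Z_{\lambda,t}$. Passing to the limit shows that \eqref{eq:top} is an isomorphism.

Let $\det a\ne0$. By Proposition \ref{prop:dim}(2), a class in $\CH_{r(n-m)}(\cZ_\lambda(a))$ is the closure of its restriction to the locus where the legs avoid $D'$, for every large $D$. On that locus the special cycle is smooth of the expected dimension. So the restriction of $\Theta_a(\phi)$ is its fundamental cycle weighted by $\phi$.
\end{proof}

\subsection{Optimality}
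Assume the hypotheses of Theorem \ref{thm:low}(2). We use the higher Siegel--Weil formula \cite[Theorem 1.1 and \S2]{FYZ1}. For $\cE$ of rank $n$ and nonsingular $a$ integral on $\cE$, it says that $\cZ^r_\cE(a)$ is proper and that
\begin{equation}\label{eq:SW}
\deg[\cZ^r_\cE(a)]=\frac1{(\log q)^r}\frac{d^r}{ds^r}\Big|_{s=0}\Bigl(q^{ds}\prod_v\Den(q_v^{-2s},\cE_v)\Bigr),\qquad d=n\deg\omega_X-\deg\cE .
\end{equation}
The local factor is $1$ for a self-dual lattice. At an inert place it is
\[
\Den(z,L)=\sum_{L\subset L'\subset L'^\vee}z^{2\,\mathrm{length}(L'/L)}\prod_{i=0}^{t(L')-1}\bigl(1-(-q_v)^iz\bigr),
\]
where $t(L')$ is the minimal number of generators of $L'^\vee/L'$.

\begin{proof}[Proof of Theorem \ref{thm:low}(2)]
\emph{Step 1: a nonzero degree.} Choose distinct inert places $v=v_1,v_2,\dots,v_r$, and put $e=2(n-m)+1\le n$. The canonical class is a square, so $\eta(\omega_X)=1$. As $r$ is even, there is a Hermitian space of rank $n$ that has a self-dual lattice exactly at the places other than the $v_j$. By weak approximation, we can therefore choose a nonsingular $a$ and an integral lattice $\cE\subset F'^n$ with these properties:
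\begin{itemize}
\item $\cE$ is self-dual outside the $v_j$, and has colength one in its dual at $v_2,\dots,v_r$;
\item $\cE_v$ is the standard lattice, and $a\equiv\mathrm{diag}(\varpi1_e,1_{n-e})$ modulo $\varpi^2$, for a local generator of $\omega_X$.
\end{itemize}
Let $\kappa$ be the residue field of $X'$ above $v$. For a subspace $W\subset\kappa^n$, put $\cE_W=\cE+\varpi^{-1}W$ and $\delta(W)=\deg[\cZ^r_{\cE_W}(a)]$. Every integral overlattice of $\cE$ has the form $\cE_W$. For each of them, all $r$ nontrivial local factors in \eqref{eq:SW} vanish at $s=0$. Hence
\[
\delta(W)=C\sum_{\substack{W'\supset W\\ \cE_{W'}\text{ integral}}}\ \prod_{i=1}^{t(\cE_{W',v})-1}\bigl(1-(-q_v)^i\bigr),
\]
with $C\ne0$ independent of $W$. Both sides are zero when $\cE_W$ is not integral. Let $\mu(W)=\mu(0,W)$ be the M\"obius function of the poset of subspaces. Inversion gives
\begin{equation}\label{eq:nonzero}
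\sum_{W\subset\kappa^n}\mu(W)\delta(W)=C\prod_{i=1}^{e-1}\bigl(1-(-q_v)^i\bigr)\ne0 .
\end{equation}

\emph{Step 2: a vector in the kernel.} Let $a_1$ be the upper left $m\times m$ block of $a$. Modulo $v$ it has corank $\min(e,m)>n-m$. For a large compact open subgroup $B\subset\Herm_m(F_v)$, put
\[
\Psi=\int_B\psi(-\pr{b,a_1})\,\omega(\nn(b))\sum_{W\subset\kappa^m}\mu(W)\Phi_{(\cO^m)_W}\,db,
\]
where $B$ has volume one. This vector lies in the subrepresentation generated by $\Phi_0$.

Its image in $\cS(\VV^m)$ is supported on integral tuples $x$ that are linearly independent modulo $v$ and satisfy $h(x,x)\equiv a_1$ modulo $v$. But an $m$-dimensional subspace of a nondegenerate $n$-dimensional Hermitian space has radical of dimension at most $n-m$. So the image of $\Psi$ is zero.

\emph{Step 3: the vector is nonzero.} Suppose that $\Psi=0$ on every component of $S$. Adding the trivial window of $\cO^{n-m}$ maps the space $\sS$ in corank $m$ to the space $\sS$ in corank $n$. Let $W'\subset\kappa^n$ satisfy $W'\cap\kappa^m=0$. Choose $c\in\GL_n(\A')$ with $c\,\cO^n=\cE_{W'}$ such that $c_v$ fixes the first $m$ basis vectors. Then $\mm(c)$ commutes with $\nn(B)$. Apply $\deg\Theta_a\circ\rho(c)$ to the image of $\Psi$; the degree is defined because the special cycles are proper. By \eqref{eq:coeff} we get
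\begin{equation}\label{eq:zero}
\sum_{W\subset\kappa^m}\mu(W)\delta(W+W')=0 .
\end{equation}

Identify the symbol $[W]$ with the indicator function of $\{U:U\supset W\}$ on the set of subspaces of $\kappa^n$. These functions are linearly independent, and $[W][W']=[W+W']$. The element $\varepsilon_j=\sum_{W\subset\kappa^j}\mu(W)[W]$ is the indicator function of $\{U:U\cap\kappa^j=0\}$. So $\varepsilon_m[W']=0$ unless $W'\cap\kappa^m=0$, and
\[
\varepsilon_n=\varepsilon_m\varepsilon_n=\sum_{W'\cap\kappa^m=0}\mu(W')\,\varepsilon_m[W'].
\]
By \eqref{eq:zero}, the linear extension of $\delta$ kills $\varepsilon_n$. This contradicts \eqref{eq:nonzero}.
\end{proof}

\end{document}
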